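\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,a4wide,hyperref}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\upO}{O}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Wh}{Wh}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\frakX}{\mathfrak{X}}
\newcommand{\frakm}{\mathfrak{m}}
\newcommand{\frakp}{\mathfrak{p}}
\newcommand{\Kt}{\widetilde{K}}
\newcommand{\brho}{\boldsymbol{\rho}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
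\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmalph}{Theorem}
\renewcommand{\thethmalph}{\Alph{thmalph}}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[Symmetry breaking for orthogonal and unitary groups]{Symmetry breaking for orthogonal and unitary groups over non-archimedean local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the symmetry breaking operators between representations induced from supercuspidal data, reducible or not, for all Gan--Gross--Prasad pairs of orthogonal and unitary groups of Bessel type over a non-archimedean local field of characteristic different from two. This covers all principal series in every rank. We construct one holomorphic family of operators and show that its values form exactly the ideal of an explicit arrangement of codimension two in the parameter space. Every operator is a derivative of this family. The multiplicity is the local number of generators of the ideal, and the dimensions of the higher Ext groups are its higher Betti numbers. In rank one we recover the classification of Ciobotaru and Frahm for $\PGL(2)$, while in higher rank the multiplicities grow exponentially.
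\end{abstract}

\maketitle

\section*{Introduction}

For a Gan--Gross--Prasad pair $(G,G')$ of orthogonal or unitary groups over a non-archimedean local field, two irreducible representations admit at most one symmetry breaking operator up to scalars \cite{AGRS10,GGP12}. This fails for reducible induced representations. Following the work of Kobayashi--Speh \cite{KS15} on real groups, Ciobotaru--Frahm \cite{CF23} classified the operators between all principal series of $\PGL(2,\EE)$ and $\PGL(2,\FF)$, where $\EE/\FF$ is quadratic. This is essentially the pair $(\SO(3,1),\SO(2,1))$. They found a holomorphic family which spans the space of operators outside a discrete set $L$ of parameters. On $L$ the family vanishes and the multiplicity is two.

In this paper we solve the classification problem in every rank. We allow arbitrary quadratic and Hermitian spaces, arbitrary odd codimension and arbitrary supercuspidal inducing data. The set $L$ becomes an arrangement of codimension two, and its singularities determine the multiplicities.

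\subsection*{Symmetry breaking operators between induced representations}

Let $\FF$ be a non-archimedean local field of characteristic $\neq2$; the residue characteristic is arbitrary. Let $\KK$ be $\FF$ or a quadratic extension of $\FF$, and write $G(V)$ for the full isometry group of a non-degenerate quadratic resp.\ Hermitian space $V$ over $\KK$. Two spaces $V,V'$ form a \emph{Bessel pair} if the larger one is the orthogonal sum of the smaller one, a line and $k\geq0$ hyperbolic planes. Such a pair has a Bessel subgroup $H$ with a character $\psi$ (see Section~\ref{sec:Bessel}). For smooth representations $\pi$ of $G=G(V)$ and $\tau$ of $G'=G(V')$ put
$$ \calS^i(\pi,\tau)=\Ext^i_H(\pi\otimes\tau\otimes\psi,\CC). $$
We call the elements of $\calS^0(\pi,\tau)$ \emph{symmetry breaking operators}. If $V'\subseteq V$ has codimension one, then $H=G'$ and $\calS^0(\pi,\tau)=\Hom_{G'}(\pi|_{G'},\tau^\vee)$.

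Let $\frakX$ be the variety of isomorphism classes of irreducible supercuspidal representations of the groups $\GL(d,\KK)$, $d\geq1$. It is a disjoint union of copies of $\CC^\times$. Put $\nu=|\det|_\KK$. For $\rho\in\frakX$ let $\overline\rho$ be the Galois conjugate (so $\overline\rho=\rho$ if $\KK=\FF$), and put
$$ \check\rho=\overline\rho^{\,\vee},\qquad \rho^*=\rho^\vee\nu^{-\frac12}. $$
Fix irreducible supercuspidal representations $\sigma,\sigma'$ of the two groups of a Bessel pair. For $z=(x,y)\in\frakX^r\times\frakX^{r'}$ consider the normalized induced representations
$$ \pi_x=x_1\times\cdots\times x_r\rtimes\sigma,\qquad \tau_y=y_1\times\cdots\times y_{r'}\rtimes\sigma'. $$
Their spaces again form a Bessel pair. The principal series are the case where $x_i,y_k$ are characters and $\sigma,\sigma'$ live on compact groups.

The number $m(\sigma,\sigma')=\dim\calS^0(\sigma,\sigma')$ is $0$ or $1$ by \cite{AGRS10} and \cite[\S15]{GGP12}; see \cite{Mez23} for positive characteristic. If it is $0$, then all $\calS^i(\pi_x,\tau_y)$ vanish (Lemma~\ref{lem:Filtration}). In the statements below we assume $m(\sigma,\sigma')=1$.

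\subsection*{Construction and classification}

Extend $x$ to the sequence
$$ (x_1,\ldots,x_{2r})=(x_1,\ldots,x_r,\check x_r,\ldots,\check x_1), $$
and write $\check a=2r+1-a$, so that $x_{\check a}=\check x_a$. Do the same for $y$. A \emph{wheel} is a subset of $\frakX^r\times\frakX^{r'}$ of one of the following types:
\begin{enumerate}[(I)]
\item $y_c=x_a^*$ and $x_b=x_a\nu$, for given $1\leq a<b\leq2r$ with $b\neq\check a$, and $1\leq c\leq2r'$;
\item $x_c=y_a^*$ and $y_b=y_a\nu$, for given $1\leq a<b\leq2r'$ with $b\neq\check a$, and $1\leq c\leq2r$;
\item $y_k=x_i^*$, and $x_i\rtimes\sigma$ and $y_k\rtimes\sigma'$ are both reducible, for given $i\leq r$ and $k\leq r'$.
\end{enumerate}
Every component of a wheel is a translate of a subtorus of codimension two. Let $L$ be the union of all wheels, and let $\calI$ be the ideal of all regular functions vanishing on $L$.

\begin{thmalph}[see Theorem~\ref{thm:Main}]\label{thm:A}
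There is a holomorphic family $\Kt_z\in\calS^0(\pi_x,\tau_y)$ with the following property. On each component of $\frakX^r\times\frakX^{r'}$, the map $\Phi\mapsto(z\mapsto\Kt_z(\Phi_z))$ identifies the $H$-coinvariants of the family $\pi_x\otimes\tau_y\otimes\psi$ with $\calI$. In particular, $\Kt_z=0$ if and only if $z\in L$.
\end{thmalph}

The family is built recursively. At each step one integrates over an open orbit and divides by the factors $L(\frac12,x_1\times y_a)$, $1\leq a\leq2r'$. Write $\frakm_z$ for the maximal ideal of $z$ and $\CC_z$ for its residue field.

\begin{thmalph}[see Corollary~\ref{cor:Classification}]\label{thm:B}
For all $z=(x,y)$ and all $i\geq0$,
$$ \calS^0(\pi_x,\tau_y)\simeq(\calI/\frakm_z\calI)^\vee,\qquad \calS^i(\pi_x,\tau_y)\simeq\Tor_i(\calI,\CC_z)^\vee. $$
Every symmetry breaking operator is obtained by applying a differential operator in the parameters to $\Kt$. If $z\notin L$, then $\calS^0=\CC\Kt_z$ and $\calS^i=0$ for $i>0$. If $z\in L$, then $\dim\calS^0\geq2$ and $\calS^1\neq0$.
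\end{thmalph}

\subsection*{Application: Explicit multiplicities}

The number of generators of $\calI$ at $z$ can often be written down.

\begin{thmalph}[see Section~\ref{sec:Explicit}]\label{thm:C}
\begin{enumerate}
\item For $r=r'=1$ the multiplicity is two if $y=x^*$ and both $\pi_x$ and $\tau_y$ are reducible, and it is one otherwise.
\item If neither $(x_1,\ldots,x_{2r})$ nor $(y_1,\ldots,y_{2r'})$ has repeated entries, the multiplicity is the number of minimal vertex covers of an explicit graph $\Gamma_z$.
\item Let $V'\subseteq V$ have codimension one, and let $n\geq2$ be the sum of the Witt indices. Then some pair of principal series has multiplicity $p_{n-1}$, where $p_1=1$, $p_2=p_3=2$ and $p_j=p_{j-2}+p_{j-3}$.
\end{enumerate}
\end{thmalph}

The classification \cite[Theorem C]{CF23} is the case $\dim V=4$, $\dim V'=3$ of (1); see Example~\ref{ex:PGL2}.

\subsection*{Relation to previous work and outlook}

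Apart from \cite{CF23}, the closest results known to us concern irreducible representations or parameters in dominant position. M\oe glin--Waldspurger \cite[\S1]{MW12} reduce the multiplicities of standard modules to the tempered case. Loeffler \cite{Loe21} treats reducible representations of Whittaker type for $\GL(2)$ over a cubic algebra. R.~Chen \cite{Che23} proves Ext vanishing for tempered representations. Chan \cite{Cha21} proves multiplicity one and Ext vanishing for standard modules of $(\GL(n+1),\GL(n))$, and observes that multiplicity one fails for other induced representations. Dominant parameters never lie in $L$, and the point of Theorem~\ref{thm:B} is that it has no dominance hypothesis.

Several ingredients of the proof are borrowed. The orbit filtration in Section~\ref{sec:Recursion}, and the device of adding auxiliary factors in order to exchange the two groups, come from \cite[\S15]{GGP12} and \cite[\S1]{MW12}; compare \cite{Cha21}. Holomorphic families and their functional equations appear in Kato--Murase--Sugano \cite{KMS03} for unramified data on split orthogonal groups. Multiplicities in families are described by coherent sheaves and complexes in \cite{AS20,CaF23}. The word ``wheel'' and the method of successive specialization in Section~\ref{sec:Classification} are taken from the theory of shuffle algebras \cite{FO01,Neg14}. What is new, to our knowledge, is the determination of the sheaf. We obtain it by comparing the two filtrations that come from $G$ and from $G'$, and no integral has to be evaluated.

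When $r+r'>2$ and the parameter has repeated entries, Theorem~\ref{thm:B} reduces the multiplicity to a finite computation in commutative algebra, but we have no closed formula for it. We do not study the supports and images of the operators, as \cite{CF23} does in rank one. General linear groups and Fourier--Jacobi models are not treated either.

\subsection*{Notation}

All representations are smooth and complex, and $\vee$ denotes the smooth dual. We write $f\doteq g$ if $f$ and $g$ agree up to an invertible regular function on each component of their domain. Put $\zeta(\rho,\rho')=L(0,\rho\times\rho'^\vee)^{-1}$. All we use is that this function generates the ideal of the diagonal on each component of $\frakX\times\frakX$. The map $\rho\mapsto\rho^*$ is an involution, and
\begin{equation}\label{eq:Star}
 y=x^*\iff\check y=(\check x\nu^{-1})^*.
\end{equation}
Hence the triples $(a,b,c)$ and $(\check b,\check a,\check c)$ define the same wheel of type (I), and likewise for type (II). We regard $y_a$ and $y_{\check a}$ as the same variable, and similarly for $x$.

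\section{Induced representations and standard intertwining operators}

We collect the known facts that will be used. Supercuspidal means that the Jacquet modules for the stabilizers of all non-zero isotropic subspaces vanish. In particular, $\upO(1,1)$ has no supercuspidal representations, and $\sigma,\sigma'$ are projective.

\subsection{Universal families}

Let $C$ be a component of $\frakX$, consisting of representations of $\GL(d,\KK)$. The restriction of $\rho\in C$ to the matrices with unit determinant is multiplicity free. Compact induction of one of its constituents gives a projective representation $\brho_C$. It is free over its endomorphism ring $\CC[C]$, and its fiber at $\rho$ is $\rho$. By Mackey theory, Schur's lemma and the existence and uniqueness of Whittaker models:
\begin{itemize}
\item the module $\Wh(\brho_C)$ of Whittaker coinvariants is free of rank one over $\CC[C]$;
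\item $(\brho_C\otimes\brho_{C'})_{\GL(d)}$ is isomorphic to the coordinate ring of $\{(\rho,\rho')\in C\times C':\rho'=\rho^\vee\}$.
\end{itemize}

For a component $Z$ of $\frakX^r\times\frakX^{r'}$ put $R=\CC[Z]$, a ring of Laurent polynomials. Let $\Pi$ and $\Theta$ be defined like $\pi_x$ and $\tau_y$, using the families $\brho_C$. Then $\Pi\otimes\Theta$ is flat over $R$, with fibers $\pi_x\otimes\tau_y$. A \emph{holomorphic family} of symmetry breaking operators is an $H$-invariant $R$-linear map $\Pi\otimes\Theta\otimes\psi\to R$.

\subsection{Standard intertwining operators}\label{sec:Intertwiners}

We state the facts for $\tau_y$; they hold equally for $\pi_x$. For $k<r'$ let $s_k$ exchange $y_k$ and $y_{k+1}$, and let $s_{r'}$ replace $y_{r'}$ by $y_{r'+1}=\check y_{r'}$. For $s=s_k$ let $T_s:\tau_y\to\tau_{sy}$ be the standard intertwining operator. Then $\widetilde T_s=\zeta(y_k,y_{k+1})T_s$ is regular in $y$, and $\widetilde T_s(sy)\widetilde T_s(y)$ is multiplication by a regular function $j_s(y)$; see \cite[IV.1, IV.3]{Wal03}. This function is known.
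\begin{enumerate}
\item[(T1)] For $k<r'$ we have $j_s\doteq\zeta(y_k,y_{k+1}\nu)\zeta(y_{k+1},y_k\nu)$. If $y_k=y_{k+1}\nu$, the image of $y_k\times y_{k+1}\to y_{k+1}\times y_k$ is not generic.
\item[(T2)] For $k=r'$ the function $j_s$ depends only on $y_{r'}$. There are numbers $t_\omega\geq0$, indexed by the points $\omega=\check\omega$ of $\frakX$, such that its divisor is $\sum_\omega\big([\omega\nu^{t_\omega}]+[\omega\nu^{-t_\omega}]\big)$. The representation $\rho\rtimes\sigma'$ is reducible if and only if $j_s(\rho)=0$.
\end{enumerate}
These statements are Harish-Chandra's and Silberger's description of the rank one Plancherel measure (\cite[\S5.4]{Sil79}, \cite{Sil80}, \cite[Proposition 1.6]{Hei11}), combined in (T1) with \cite{Zel80}.

For orthogonal groups, (T2) follows from the corresponding statement for special orthogonal groups by Clifford theory. On restriction, $\rho\rtimes\sigma'$ becomes a sum of at most two representations induced from supercuspidals, and $j_s$ does not change. If the Weyl group of the special orthogonal group does not stabilize their inertial classes, the Plancherel measure has no zeros or poles and all $t_\omega$ on that component are $0$.

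\subsection{Jacquet modules}

Let $r_d$ be the normalized Jacquet functor for the stabilizer of an isotropic subspace of dimension $d$; it is zero if there is no such subspace. For a component $C\subseteq\frakX$ of degree $d$ define the exact functor
$$ J\tau=(\brho_C\nu^{\frac12}\otimes r_d\tau)_{\GL(d)}. $$
For $1\leq a\leq2r'$ let $\Theta^{(a)}$ be the family $\Theta$ with the variable $y_a$ omitted. Let $w_a$ be the signed permutation that moves $y_a$ to the first place and keeps the other variables in order. If $a\leq r'$, it moves $y_a$ to the left. If $a>r'$, it moves $y_{\check a}$ to the last place, applies $s_{r'}$, and moves the result to the front. Let $T_{w_a}$ be the corresponding product of operators $T_s$, which is the standard intertwining operator of $w_a$.

\begin{lemma}\label{lem:Geometric}
There is a filtration $J\Theta=F_1\supseteq\cdots\supseteq F_{2r'+1}=0$ with
$$ F_a/F_{a+1}\simeq\Theta^{(a)}\otimes\CC[\{(\rho,y_a):\rho\in C,\ y_a=\rho^*\}]. $$
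The $a$-th quotient for $y$ is the first quotient for $w_ay$. Up to a unit, the map $F_a\to F_a/F_{a+1}$ is $J(T_{w_a})$ followed by the first quotient map.
\end{lemma}

\begin{proof}
This is the geometric lemma \cite[Theorem 5.2]{BZ77}. By cuspidality, only the cells of those $w_a$ for which $y_a$ has degree $d$ contribute, and their closure order is compatible with the order of the indices. On sections vanishing on the smaller cells, the integral defining $T_{w_a}$ on the Levi subgroup converges trivially and is the quotient map of the geometric lemma; see \cite[I.3, IV.1]{Wal03}.
\end{proof}

\section{A recursion for symmetry breaking operators}\label{sec:Recursion}

We derive an exact sequence that removes the first inducing factor from either of the two representations.

\subsection{The orbit filtration}\label{sec:Bessel}

Suppose $V=V'\oplus\KK v\oplus(Y\oplus Y')$, where $v$ is anisotropic and $Y,Y'$ are dual isotropic subspaces of dimension $k$. Let $U\subseteq G$ be the unipotent radical of the stabilizer of a full flag in $Y$. It acts on $Y\oplus\KK v$ by upper triangular unipotent matrices. The Bessel subgroup is $H=G'\ltimes U$, and $\psi$ is the pullback of a generic character of these matrices. Put
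$$ \calB_i(\pi,\tau)=\calB_i(\tau,\pi)=H_i(H,\pi\otimes\tau\otimes\psi), $$
the derived functors of coinvariants. Then $\calS^i=\calB_i^\vee$. We use Shapiro's lemma and Frobenius reciprocity for these functors as in \cite{Pra18}. By Witt cancellation, any two spaces in the Witt towers of $V$ and $V'$ form a Bessel pair, in a way that is unique up to isometry.

\begin{lemma}[cf.\ {\cite[\S15]{GGP12}, \cite[\S1]{MW12}}]\label{lem:Orbits}
Let $V=V'\oplus\KK e$. Let $\Sigma$ be a representation of $\GL(d,\KK)$, and let $\pi_0$ be a representation of $G(V_0)$ such that $\Sigma\rtimes\pi_0$ is a representation of $G$. Then $(\Sigma\rtimes\pi_0)|_{G'}$ has a natural filtration with the following quotients, from top to bottom:
\begin{itemize}
\item $Q_0=\Sigma\nu^{\frac12}\rtimes(\pi_0|_{G(V_0')})$, where $V_0'\subseteq V_0$ has codimension one, and $Q_0=0$ if $V'$ has Witt index less than $d$;
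\item for $0<j<d$, a representation $Q_j$ parabolically induced from the stabilizer of an isotropic $(d-j)$-space, where $\GL(d-j)$ acts through an unramified twist of the derivative $\Sigma^{(j)}$;
\item $Q_d=\Wh(\Sigma)\otimes\ind_H^{G'}(\pi_0\otimes\psi)$, where $H$ is the Bessel subgroup of $(V',V_0)$.
\end{itemize}
If $\Sigma$ is supercuspidal, then $Q_j=0$ for $0<j<d$.
\end{lemma}

\begin{proof}
By Witt's theorem, $G'$ has at most two orbits on the isotropic $d$-spaces $X\subseteq V$. The closed orbit $X\subseteq V'$ gives $Q_0$, because the quotient of the two modulus characters is $\nu$.

A point of the open orbit has the form $X=Y\oplus\KK(v+e)$, with $Y\subseteq V'$ isotropic and $v\in V'$ an anisotropic vector orthogonal to $Y$. Its stabilizer is $(\GL(Y)\times G(V_0))\ltimes N_Y$, where $N_Y$ is the unipotent radical of the stabilizer of $Y$ in $G'$. This group acts on $X$ through the mirabolic subgroup and on $X^\perp/X$ through $G(V_0)$.

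Now insert the Bernstein--Zelevinsky filtration \cite[\S3.5]{BZ77} of the restriction of $\Sigma$ to the mirabolic subgroup. The bottom layer is $\Wh(\Sigma)$ tensored with the representation compactly induced from a generic character, and it gives $Q_d$. The $j$-th layer is compactly induced from a subgroup preserving a $(d-j)$-space in $Y$. The unipotent radical of the stabilizer of this space in $G'$ acts trivially on the inducing representation, so induction in stages gives $Q_j$. The last assertion holds because the intermediate derivatives of a supercuspidal representation vanish.
\end{proof}

Call $\Sigma$ \emph{disjoint} from $\tau$ if no member of its cuspidal support is an unramified twist of $\rho^\vee$ or $\check\rho^\vee$, for any general linear factor $\rho$ in the cuspidal support of $\tau$. In that case Frobenius reciprocity and the Bernstein decomposition for $\GL(d-j)$ show that $Q_j\otimes\tau$ has no homology for $j<d$. Thus, in the situation of Lemma~\ref{lem:Orbits},
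\begin{equation}\label{eq:Disjoint}
 \calB_i(\Sigma\rtimes\pi_0,\tau)\simeq\Wh(\Sigma)\otimes\calB_i(\pi_0,\tau).
\end{equation}

\subsection{The exact sequence}

Fix a finite union $\frakX_0$ of components of $\frakX$ that is stable under $\rho\mapsto\rho^\vee$ and $\rho\mapsto\check\rho$. From now on, all general linear factors in cuspidal supports are taken from $\frakX_0$. This is no loss, since each component $Z$ involves only finitely many components of $\frakX$. The only exceptions are two auxiliary characters $\xi,\xi'\notin\frakX_0$ of $\KK^\times$, chosen so that $\xi'$ is not an unramified twist of $\xi^\vee$ or $\check\xi^\vee$. Write $\xi^{[a]}=\xi\times\cdots\times\xi$ with $a$ factors. Its space of Whittaker coinvariants is one-dimensional.

\begin{lemma}\label{lem:Padding}
Put $\pi^+=\xi^{[a]}\rtimes\pi$ and $\tau^+=\xi'^{[b]}\rtimes\tau$, where $a,b\geq0$ are such that the dimensions of the two new spaces differ by one. Then $\calB_i(\pi^+,\tau^+)\simeq\calB_i(\pi,\tau)$, naturally in $\pi$ and $\tau$.
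\end{lemma}

\begin{proof}
By \eqref{eq:Disjoint} with $d=1$, we may delete an auxiliary character from the larger side. Hence the left hand side does not depend on $(a,b)$. Choose $(a,b)$ so that only the side which was smaller is enlarged, and so that it becomes the larger one. Then apply \eqref{eq:Disjoint} with $\Sigma=\xi^{[a]}$ or $\Sigma=\xi'^{[b]}$.
\end{proof}

\begin{proposition}\label{prop:Recursion}
For every Bessel pair, whichever of the two spaces is larger, there is a long exact sequence of $\CC[C]$-modules, natural in $\pi_0$ and $\tau$:
$$ \cdots\to\CC[C]\otimes\calB_i(\pi_0,\tau)\to\calB_i(\brho_C\rtimes\pi_0,\tau)\to\calB_i(\pi_0,J\tau)\to\cdots. $$
Moreover, $\calB_0(\Sigma\rtimes\pi_0,\sigma')=0$ if $\Wh(\Sigma)=0$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:Padding} so that the first space becomes larger by one. By (T1) we have $\xi^{[a]}\times\brho_C\simeq\brho_C\times\xi^{[a]}$, so the middle term is $\calB_i(\brho_C\rtimes\pi_0^+,\tau^+)$. Use Lemma~\ref{lem:Orbits} with $\Sigma=\brho_C$.

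The homology of $Q_d\otimes\tau^+$ is $\CC[C]\otimes\calB_i(\pi_0^+,\tau^+)$. By \eqref{eq:Disjoint} and Lemma~\ref{lem:Padding},
$$ \calB_i(\pi_0^+,\tau^+)\simeq\calB_i(\xi^{[d]}\rtimes\pi_0^+,\tau^+)\simeq\calB_i(\pi_0,\tau). $$
The homology of $Q_0\otimes\tau^+$ is $\calB_i(\pi_0^+,J\tau^+)$, by Frobenius reciprocity and the projectivity of $\brho_C$. Since $\xi'\notin\frakX_0$, only one term of the geometric lemma contributes to $J\tau^+$, and $J\tau^+\simeq\xi'^{[b]}\rtimes J\tau$. Lemma~\ref{lem:Padding} now gives the third term.

For the last assertion, enlarge both sides in the same way and apply \eqref{eq:Disjoint} to $\xi^{[a]}\times\Sigma$. This representation is not generic, and it is disjoint from $\xi'^{[b]}\rtimes\sigma'$.
\end{proof}

\section{A holomorphic family of symmetry breaking operators}

We construct $\Kt$ by induction on $r+r'$ and study its residues. Put $M=\calB_0(\Pi,\Theta)$, an $R$-module for each component $Z$. A holomorphic family is the same as an $R$-linear map $M\to R$. For $r\geq1$ and $1\leq a\leq2r'$ put
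$$ \zeta_a=\zeta(y_a,x_1^*)=L(\tfrac12,x_1\times y_a)^{-1},\qquad H_a=\{\zeta_a=0\},\qquad P=\zeta_1\cdots\zeta_{2r'}. $$
On $Z$ each $\zeta_a$ is a unit or a prime, and the non-empty $H_a$ are distinct tori. Statements about an empty $H_a$ are to be ignored.

\subsection{The filtration and the case $r'=0$}

\begin{lemma}\label{lem:Filtration}
We have $\calB_i(\Pi,\Theta)=0$ for $i>0$, and $M=0$ if $m(\sigma,\sigma')=0$. For $r\geq1$ there is a filtration $M=M_1\supseteq\cdots\supseteq M_{2r'+1}$ with the following properties.
\begin{itemize}
\item $M_{2r'+1}$ is obtained by extending scalars to $R$ from the module for the data with $x_1$ omitted.
\item $M_a/M_{a+1}$ is obtained by extending scalars to $\CC[H_a]=R/\zeta_aR$ from the module for the data with $x_1$ and $y_a$ omitted.
\end{itemize}
The same holds with the roles of $x$ and $y$ exchanged.
\end{lemma}

\begin{proof}
For $r=r'=0$ the higher homology vanishes, since taking $U$-coinvariants is exact and $\sigma,\sigma'$ are projective. Otherwise we may assume $r\geq1$. Combine Proposition~\ref{prop:Recursion} with Lemma~\ref{lem:Geometric}. By induction no piece has higher homology, so all long exact sequences reduce to short ones.
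\end{proof}

From now on $m(\sigma,\sigma')=1$. If $r'=0$, Lemma~\ref{lem:Filtration} gives an isomorphism $\Kt:M\to R$.

\begin{lemma}\label{lem:Base}
Let $r'=0$. There is a regular function $\beta$ on $\frakX_0$, independent of $r$, such that for $s=s_k$
$$ \Kt_{sz}\circ\widetilde T_s\doteq\Kt_z\cdot\begin{cases}\zeta(x_k,x_{k+1}\nu)&\text{if $k<r$,}\\\beta(\check x_r)&\text{if $k=r$.}\end{cases} $$
The function $\beta$ has exactly one zero on each line $\omega\nu^\RR$ with $\omega=\check\omega$, and no other zeros. These zeros are simple. The representation $\rho\rtimes\sigma$ is reducible if and only if $\beta(\rho)\beta(\check\rho)=0$.
\end{lemma}

\begin{proof}
Since $M$ is free of rank one, $\Kt_{sz}\circ\widetilde T_s=c(z)\Kt_z$ with $c\in R$, and $c(z)c(sz)=j_s$. By naturality in Proposition~\ref{prop:Recursion}, omitting $x_1,\ldots,x_{k-1}$ changes $c$ only by a unit. So we may assume $k=1$.

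If $r=1$, put $\beta(\rho)=c(\check\rho)$. Then $\beta(\rho)\beta(\check\rho)=j_s(\rho)$, and the assertions follow from (T2). This includes the case $t_\omega=0$, where $j_s$ has a double zero at $\omega$.

If $r>1$ and $x_1=x_2\nu$, the image of $\widetilde T_s$ is induced from a non-generic representation. It carries no symmetry breaking operator by Proposition~\ref{prop:Recursion}. Hence $\zeta(x_1,x_2\nu)$ divides $c$, and (T1) forces $c\doteq\zeta(x_1,x_2\nu)$.
\end{proof}

Let $\beta'$ be the analogous function for $r=0$. For $a\neq b$ in $\{1,\ldots,2r'\}$ put
$$ d_{ab}=\begin{cases}\zeta(y_b,y_a\nu)&\text{if $b\neq\check a$,}\\\beta'(y_a)&\text{if $b=\check a$.}\end{cases} $$

\begin{theorem}\label{thm:Main}
On every component $Z$ there is an isomorphism of $R$-modules $\Kt:M\to\calI$. For the reflections $s=s_k$ acting on $y$ it satisfies
\begin{equation}\label{eq:FE}
 \Kt_{sz}\circ\widetilde T_s\doteq d_{k+1,k}\,\Kt_z,
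\end{equation}
and the analogous equations hold for the reflections acting on $x$.
\end{theorem}

If $r=0$ or $r'=0$, then $L$ is empty and the theorem is Lemma~\ref{lem:Base}. Until the end of Section~\ref{sec:Ideal} we assume that $r,r'\geq1$, and that the theorem holds on all components for smaller values of $r+r'$.

\subsection{Construction of the family}

Let $\calI^x\subseteq R$ be the ideal of the union of the wheels that do not involve $x_1$. Define $\calI^y$ in the same way with $y_1$. Let $\calI^{(a)}\subseteq\CC[H_a]$ be the ideal of the union of the wheels that involve neither $x_1$ nor $y_a$, intersected with $H_a$. The zero sets of these ideals have codimension at least two in $Z$ resp.\ $H_a$. The induction hypothesis gives isomorphisms
$$ \Kt^-:M_{2r'+1}\to\calI^x,\qquad \Kt^{(a)}:M_a/M_{a+1}\to\calI^{(a)}. $$
Since $\zeta_aM_a\subseteq M_{a+1}$, we can define
$$ \kappa_a:M_a\to R,\quad\kappa_a(\Phi)=\Kt^-(\zeta_a\cdots\zeta_{2r'}\Phi),\qquad I_a=\kappa_a(M_a),\qquad \Kt=\kappa_1. $$
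We have $\kappa_a=\zeta_a\kappa_{a+1}$ on $M_{a+1}$, and $\kappa_a(\Phi)=\kappa_{a+1}(\zeta_a\Phi)$ for $\Phi\in M_a$. Therefore
\begin{equation}\label{eq:Chain}
 \zeta_aI_{a+1}\subseteq I_a\subseteq I_{a+1},\qquad I_{2r'+1}=\calI^x.
\end{equation}

On $M_{2r'+1}$ we have $\Kt=P\Kt^-$. The function $P$ is invariant under the reflections acting on $y$, and the inclusion of $M_{2r'+1}$ is natural in $\Theta$. So \eqref{eq:FE} for $\Kt^-$ gives \eqref{eq:FE} for $\Kt$ on $M_{2r'+1}$. It then holds on $M$, because $PM\subseteq M_{2r'+1}$.

Exchanging $x$ and $y$ yields a second family $\Kt':M\to R$, which we call the \emph{mirror family}. In its construction $P$ is replaced by $P'=\prod_{c=1}^{2r}\zeta(x_c,y_1^*)$. Put
$$ E=\prod_{1<c<2r}\zeta(x_c,x_1\nu). $$
The first factor of $P'$ is $\zeta_1$, up to a unit. On $H_{2r'}$ we have $y_1^*=\check x_1\nu^{-1}$ by \eqref{eq:Star}, and $\zeta(x_1,x_1\nu)$ has no zeros. Hence
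\begin{equation}\label{eq:Mirror}
 (P'/\zeta_1)|_{H_{2r'}}\doteq E.
\end{equation}
In particular, $P'$ does not vanish identically on $H_{2r'}$.

\subsection{Residue identities}

Modulo $\zeta_a$, the map $\kappa_a$ factors through $M_a/M_{a+1}\simeq\calI^{(a)}$. Since $\CC[H_a]$ is normal, every homomorphism $\calI^{(a)}\to\CC[H_a]$ is multiplication by a regular function. So there is $\gamma_a\in\CC[H_a]$ with
\begin{equation}\label{eq:Residue}
 \kappa_a(\Phi)|_{H_a}=\gamma_a\Kt^{(a)}(\Phi)\quad(\Phi\in M_a),\qquad I_a|_{H_a}=\gamma_a\calI^{(a)}.
\end{equation}
Define the rational function $e=\gamma_1/\prod_{b>1}d_{1b}$ on the components of $H_1$. Note that $w_a$ maps $H_a$ onto $H_1$.

\begin{lemma}\label{lem:Residues}
We have $\gamma_a\doteq(e\circ w_a)\prod_{b>a}d_{ab}$. In particular $\gamma_{2r'}\doteq e\circ w_{2r'}$, so $e$ is regular.
\end{lemma}

\begin{proof}
Put $D=\prod_{b<a}\zeta(y_b,y_a)$. The reflections composing $w_a$ correspond bijectively to the indices $b<a$. For those that move $y_{\check a}$ to the right, use $\zeta(y_k,y_l\nu)\doteq\zeta(\check y_l,\check y_k\nu)$. Thus $DT_{w_a}$ is regular, and \eqref{eq:FE} gives
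$$ \Kt_{w_az}\circ DT_{w_a}\doteq\prod_{b<a}d_{ab}\cdot\Kt_z. $$
Apply both sides to $\Phi\in M_a$ and restrict to $H_a$.

By Lemma~\ref{lem:Geometric} and naturality, the image of $DT_{w_a}\Phi$ in the first quotient for $w_aZ$ is, up to a unit, $D$ times the image of $\Phi$ in $M_a/M_{a+1}$. So the left hand side becomes $D\cdot(\gamma_1\circ w_a)\Kt^{(a)}(\Phi)$. On the right, $\Kt(\Phi)=\zeta_1\cdots\zeta_{a-1}\kappa_a(\Phi)$ restricts to $D\gamma_a\Kt^{(a)}(\Phi)$. Hence
$$ \gamma_1\circ w_a\doteq\gamma_a\prod_{b<a}d_{ab}. $$
Finally, $w_a$ carries $y_a$ to the first place and permutes the other entries, so
$$ \Big(\prod_{b>1}d_{1b}\Big)\circ w_a\doteq\prod_{b\neq a}d_{ab}. $$
Dividing the two identities gives the claim.
\end{proof}

\begin{lemma}\label{lem:Injective}
No $\gamma_a$ is zero. The map $\Kt$ is injective, $\Kt\doteq\Kt'$, and $I_{a+1}=\{f\in R:\zeta_af\in I_a\}$.
\end{lemma}

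\begin{proof}
Suppose $H_{2r'}\neq\emptyset$ and localize at $\frakp=\zeta_{2r'}R$. By \eqref{eq:Mirror}, $P'$ is a unit in $R_\frakp$. The mirror filtration therefore gives $M_\frakp\simeq\calI^y_\frakp=R_\frakp$.

In the original filtration $M_\frakp=(M_{2r'})_\frakp$, and its quotient by $(M_{2r'+1})_\frakp$ has length one. Hence $(M_{2r'+1})_\frakp=\zeta_{2r'}M_\frakp$. It follows that $(I_{2r'})_\frakp=\calI^x_\frakp=R_\frakp$, and so $\gamma_{2r'}\neq0$. This holds on every component, and Lemma~\ref{lem:Residues} gives $\gamma_a\neq0$ for all $a$.

By \eqref{eq:Residue}, if $\Phi\in M_a$ and $\zeta_a$ divides $\kappa_a(\Phi)$, then $\Phi\in M_{a+1}$. This proves the formula for $I_{a+1}$. It also shows that the kernel of $\Kt$ lies in $M_{2r'+1}$, where $\Kt=P\Kt^-$ is injective.

The ideal $I_1$ contains $P\calI^x$, so the only divisors on which it could vanish are the $H_a$. It also contains $\zeta_1\cdots\zeta_{a-1}I_a$, which does not vanish on $H_a$. Thus the zero set of $I_1$ has codimension at least two, and the same holds for the image of $\Kt'$. The ratio of $\Kt$ and $\Kt'$ is therefore a rational function with trivial divisor, that is, a unit.
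\end{proof}

In particular, the functional equations for the reflections acting on $x$ hold for $\Kt$, since they hold for $\Kt'$.

\begin{lemma}\label{lem:Divides}
The function $\gamma_a$ divides $E\prod_{b>a}d_{ab}$ in $\CC[H_a]$.
\end{lemma}

\begin{proof}
Since $\Kt\doteq\Kt'$, the mirror version of \eqref{eq:Chain} gives $P'\calI^y\subseteq I_1$. By Lemma~\ref{lem:Injective} and \eqref{eq:Chain},
$$ (P'/\zeta_1)\calI^y\subseteq I_2\subseteq I_{2r'}. $$
Restrict this to $H_{2r'}$. There $y_1$ is a function of the remaining variables, so the restriction of $\calI^y$ has a zero set of codimension at least two. By \eqref{eq:Mirror} and \eqref{eq:Residue}, $\gamma_{2r'}$ divides $E$. As $E$ does not depend on $y$, Lemma~\ref{lem:Residues} shows that $e$ divides $E$, and the claim follows for all $a$.
\end{proof}

\section{Classification of symmetry breaking operators}\label{sec:Classification}

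We now prove that $I_1=\calI$, which completes the induction, and then pass to the fibers.

\subsection{The image of the family}\label{sec:Ideal}

First we express the wheels of type (III) in terms of $\beta$ and $\beta'$. The next lemma is proved at the stage $r=r'=1$ of the induction. This stage precedes all others with $r,r'\geq1$.

\begin{lemma}\label{lem:TypeIII}
Let $y=x^*$ in $\frakX_0$. Then $\beta(x)=0$ if and only if $\beta'(y)=0$, and this happens if and only if $x\rtimes\sigma$ and $y\rtimes\sigma'$ are both reducible.
\end{lemma}

\begin{proof}
Take $r=r'=1$, so that $E=1$ and $\calI^{(1)}=\CC[H_1]$. By \eqref{eq:Residue} and Lemmas~\ref{lem:Residues} and~\ref{lem:Divides}, the ideal $I_1|_{H_1}$ is generated by $\beta'(y)$. The mirror family has the same image, so this ideal is also generated by $\beta(x)$. This gives the first equivalence. At a common zero both representations are reducible by Lemma~\ref{lem:Base}.

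Conversely, suppose both are reducible. Then $y=\omega\nu^t$ with $\omega=\check\omega$ and $t\in\RR$, and $x=\omega^\vee\nu^{-t-1/2}$. Let $\omega\nu^{t_0}$ be the zero of $\beta'$ on the line $\omega\nu^\RR$. Then $\omega^\vee\nu^{-t_0-1/2}$ is the zero of $\beta$ on $\omega^\vee\nu^\RR$. Lemma~\ref{lem:Base} gives $t^2=t_0^2$ and $(t+\frac12)^2=(t_0+\frac12)^2$. Hence $t=t_0$.
\end{proof}

We can now read off wheels from the factors in Lemma~\ref{lem:Divides}. On $H_a$, the equation $d_{ab}=0$ with $b>a$ defines a wheel of type (II) if $b\neq\check a$, and one of type (III) if $b=\check a$. By \eqref{eq:Star}, every wheel of these two types that involves $x_1$ arises in this way. The zero set of $E$ on $H_a$ consists of wheels of type (I).

\begin{proof}[End of the proof of Theorem~\ref{thm:Main}]
\emph{The inclusion $I_1\subseteq\calI$.} By \eqref{eq:Chain} we have $I_1\subseteq\calI^x$, so $I_1$ vanishes on all wheels not involving $x_1$. Moreover $I_1\subseteq I_a$, so by \eqref{eq:Residue} and Lemma~\ref{lem:Residues} every element of $I_1|_{H_a}$ is divisible by $\prod_{b>a}d_{ab}$. Hence $I_1$ vanishes on all wheels of types (II) and (III). The same argument for the mirror family shows that it vanishes on all wheels of type (I).

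\emph{The inclusion $\calI\subseteq I_1$.} Let $f\in\calI$, and suppose that $f=\zeta_1\cdots\zeta_{a-1}g$ with $g\in R$ and $a\leq2r'$. We show that $f$ can be modified by an element of $I_1$ so that it becomes divisible by $\zeta_1\cdots\zeta_a$. We may assume $H_a\neq\emptyset$.

Use $x_2,\ldots,x_r$ and $y$ as coordinates on $H_a$, and consider
$$ D=\prod_{b<a}\zeta(y_b,y_a),\qquad Q=\prod_{1<c<2r}\zeta(x_c,y_a^*\nu)\prod_{b>a}d_{ab}. $$
The product $DQ$ is squarefree. Indeed, its prime divisors involving a second variable are among the graphs $x_c=y_a^*\nu$, $y_b=y_a$ and $y_b=y_a\nu$ with $b\neq a,\check a$. These are pairwise distinct, and each occurs at most once. The only factor involving $y_a$ alone is $\beta'(y_a)$ if $a<\check a$, and $\zeta(\check y_a,y_a)$ if $a>\check a$. Both have simple zeros.

The function $f|_{H_a}\doteq D\cdot g|_{H_a}$ vanishes on $\{Q=0\}\subseteq L$. So $Q$ divides $g|_{H_a}$, and by Lemma~\ref{lem:Divides} we can write $g|_{H_a}=\gamma_ah$ with $h\in\CC[H_a]$.

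For any fixed values of the other coordinates, $D\gamma_a$ is a non-zero function of $y_a$. The wheels defining $\calI^{(a)}$ impose no condition on $y_a$, and $f$ vanishes on them. Hence $h\in\calI^{(a)}$. By \eqref{eq:Residue} there is $g'\in I_a$ with $g\equiv g'$ modulo $\zeta_a$. Now
$$ \zeta_1\cdots\zeta_{a-1}g'\in I_1\subseteq\calI, $$
and subtracting this element from $f$ gives the required modification.

Starting from $a=1$, after $2r'$ steps we may assume that $f=Pg$. No component of a wheel not involving $x_1$ lies in any $H_a$. Hence $g\in\calI^x$, and $f\in P\calI^x\subseteq I_1$.
\end{proof}

\subsection{The operators at a fixed parameter}

For $\lambda\in(\calI/\frakm_z\calI)^\vee$ and $\phi\in\pi_x\otimes\tau_y$, choose $\Phi\in\Pi\otimes\Theta$ with $\Phi_z=\phi$ and put
$$ \Kt_z^\lambda(\phi)=\lambda(\Kt(\Phi)). $$

\begin{corollary}\label{cor:Classification}
The map $\lambda\mapsto\Kt_z^\lambda$ is an isomorphism $(\calI/\frakm_z\calI)^\vee\to\calS^0(\pi_x,\tau_y)$. Every $\lambda$ is given by a differential operator followed by evaluation at $z$. For all $i\geq0$,
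$$ \calS^i(\pi_x,\tau_y)\simeq\Tor_i^R(\calI,\CC_z)^\vee. $$
If $z\notin L$, then $\calS^0=\CC\Kt_z$ and $\calS^i=0$ for $i>0$. If $z\in L$, then $\dim\calS^0\geq2$ and $\calS^1\neq0$.
\end{corollary}

\begin{proof}
Since $\Pi\otimes\Theta$ is flat over $R$, the Koszul complex of $\frakm_z$ resolves $\pi_x\otimes\tau_y$ by finite sums of copies of $\Pi\otimes\Theta$. These have no higher homology by Lemma~\ref{lem:Filtration}. Hence
$$ \calB_i(\pi_x,\tau_y)\simeq\Tor_i^R(M,\CC_z), $$
and Theorem~\ref{thm:Main} gives both isomorphisms.

By the Artin--Rees lemma, $\frakm_z^N\cap\calI\subseteq\frakm_z\calI$ for large $N$. So $\lambda$ extends to a linear form on $R/\frakm_z^N$, which is a differential operator evaluated at $z$.

If $z\notin L$, the localization of $\calI$ at $z$ is the unit ideal. If $z\in L$, it is an ideal of height two, and so it is neither principal nor free.
\end{proof}

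\section{Application: Explicit multiplicities}\label{sec:Explicit}

We count the generators of $\calI$ in two situations.

\subsection{Rank one}

For $r=r'=1$ only wheels of type (III) occur, and they are isolated points. At such a point $\calI$ is locally the maximal ideal of a smooth surface. This gives:

\begin{corollary}\label{cor:RankOne}
Let $r=r'=1$. If $y=x^*$ and both $\pi_x$ and $\tau_y$ are reducible, then $\calS^0(\pi_x,\tau_y)$ is two-dimensional, with the two first partial derivatives of $\Kt$ as a basis, and $\dim\calS^1(\pi_x,\tau_y)=1$. Otherwise $\calS^0(\pi_x,\tau_y)=\CC\Kt_z$.
\end{corollary}

Here reducibility refers to the full isometry groups, which matters in the next example.

\begin{example}\label{ex:PGL2}
Let $\KK=\FF$ and let $\EE/\FF$ be quadratic. Let $V$ be the space of Hermitian $2\times2$ matrices over $\EE$ with the determinant form, and let $V'$ be the subspace of symmetric matrices. Then
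$$ \SO(V)=\{g\in\GL(2,\EE):\det g\in\FF^\times\}/\FF^\times\supseteq\SO(V')=\PGL(2,\FF). $$
The principal series of $\PGL(2,\EE)$ induced from a character $\mu$ of $\EE^\times$ pulls back to the principal series $x\rtimes\theta$ of $\SO(V)$. Here $x=\mu|_{\FF^\times}$, and $\theta$ is the restriction of $\mu$ to the norm one group $\SO(2)$.

By Frobenius reciprocity, the operators from this representation to the principal series of $\PGL(2,\FF)$ with character $\eta$ form the space
$$ \calS^0\big(x\rtimes\Ind_{\SO(2)}^{\upO(2)}\theta,\ \eta^{-1}\rtimes\sigma'\big), $$
where $\sigma'$ is the trivial character of $\upO(1)$. Exactly one irreducible summand $\sigma$ of $\Ind\theta$ has $m(\sigma,\sigma')=1$.

The conditions of Corollary~\ref{cor:RankOne} for $y=\eta^{-1}$ say that $\eta=x\nu^{1/2}$, that $\eta^2=\nu^{\pm1}$, and that $x\rtimes\sigma$ is reducible. The first two force $x^2\in\{\nu^{-2},1\}$. If $x^2=\nu^{-2}$, reducibility means $\mu^2=|\cdot|_\EE^{-1}$. If $x^2=1$, it means $\mu^2\neq1$. Indeed, for $\theta^2\neq1$ the representation splits on induction from $\SO(V)$ to $\upO(V)$. For $\theta^2=1$ the character $\mu^2$ is at most quadratic and trivial on $\FF^\times$, and the irreducible principal series of $\PGL(2,\EE)$ splits on $\SO(V)$ exactly when $\mu^2\neq1$.

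So the multiplicity is two if and only if
$$ \eta=\mu|_{\FF^\times}\,|\cdot|_\FF^{\frac12}\qquad\text{and}\qquad\Big(\mu^2=|\cdot|_\EE^{-1}\quad\text{or}\quad\mu^2\neq1,\ \mu^2|_{\FF^\times}=1\Big), $$
and it is one otherwise. This is \cite[Theorem C]{CF23}, with the exceptional set written without coordinates.
\end{example}

\subsection{Parameters without repetitions}

Suppose that at the point $z$ the entries $x_1,\ldots,x_{2r}$ are pairwise distinct, and so are $y_1,\ldots,y_{2r'}$. A \emph{link} is a divisor $D_{a,c}=\{y_c=x_a^*\}$ passing through $z$.

By \eqref{eq:Star}, a wheel of type (I) through $z$ is the intersection $D_{a,c}\cap D_{\check b,\check c}$ of two links, and similarly for type (II). Near $z$, a wheel of type (III) is the intersection of the link $D_{i,k}$ with the divisor on which $y_k$ is constant. Let $\Gamma_z$ be the graph whose vertices are the links and these additional divisors. It has one edge for each wheel through $z$, joining the two divisors that cut out the wheel.

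\begin{proposition}\label{prop:Graph}
For such $z$, the dimension of $\calS^0(\pi_x,\tau_y)$ is the number of minimal vertex covers of $\Gamma_z$.
\end{proposition}

\begin{proof}
Use the exponents $u_i,v_k$ of the unramified twists of $x_i,y_k$ as analytic coordinates centered at $z$. Each link has an equation $u_i\pm v_k=0$.

Consider the auxiliary graph whose vertices are the $r+r'$ variables and whose edges are the links. As there are no repetitions, each index $a$ and each index $c$ occurs in at most one link. So every vertex has degree at most two. A walk without backtracking that leaves an $x$-variable through $D_{a,c}$ continues through some $D_{\check b,\check c}$, and \eqref{eq:Star} gives $x_b=x_a\nu$. It then leaves through a link with first index $b$. The entries thus get twisted by $\nu$ at every second step, so the walk never closes up. The auxiliary graph is therefore a union of paths.

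If a path contains a link belonging to a wheel of type (III), then all its $y$-variables lie on one line $\omega\nu^\RR$. The function $\beta'$ has only one zero on this line, so there is only one such wheel for this path.

It follows that the equations $t_p$ of the vertices $p$ of $\Gamma_z$ are linearly independent. In the completed local ring we get
$$ \calI=\bigcap_{\{p,p'\}\text{ an edge}}(t_p,t_{p'}). $$
The minimal generators of this monomial ideal are the products of the $t_p$ over the minimal vertex covers. Now apply Corollary~\ref{cor:Classification}.
\end{proof}

\begin{example}
Let $V'\subseteq V$ have codimension one and Witt indices $r'\geq1$ and $r\in\{r',r'+1\}$, and put $n=r+r'$. Take for $\sigma,\sigma'$ the trivial representations of the groups of the anisotropic kernels. One of these kernels has codimension one in the other, so $m(\sigma,\sigma')=1$. Choose a character $\rho$ of $\KK^\times$ with $\rho\overline\rho\notin\nu^\RR$ and put
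$$ x_i=\rho\nu^i,\qquad y_k=\overline\rho\nu^{k+\frac12}. $$
There are no repetitions and no wheels of type (III) through this point. The links are given by $\check y_k=x_k^*$ and $y_k=(\check x_{k+1})^*$. There are $n-1$ of them, and consecutive ones meet in a wheel, alternately of type (I) and (II). So $\Gamma_z$ is a path with $n-1$ vertices.

Minimal vertex covers are the complements of maximal independent sets. In a path, such a set contains exactly one of the first two vertices. Their number $p_j$ for a path with $j$ vertices therefore satisfies $p_j=p_{j-2}+p_{j-3}$. The multiplicity is $p_{n-1}$, which for $n=2,3,4,\ldots$ equals $1,2,2,3,4,5,7,9,12,\ldots$ and grows exponentially. This completes the proof of Theorem~\ref{thm:C}.
\end{example}

\end{document}
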